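# The Lopatinskii–Shapiro condition for maximally subelliptic boundary value problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the boundary value problems for weighted Hörmander vector fields that satisfy maximal estimates at a non-characteristic boundary point. The criterion is the injectivity of model operators in irreducible unitary representations of nilpotent groups. It applies to systems of any order with arbitrary differential boundary conditions, and it gives sharp regularity in the adapted Besov and Triebel–Lizorkin spaces. This extends both the Agmon–Douglis–Nirenberg estimates and the solution of the Helffer–Nourrigat conjecture.

## 1. Introduction

### 1.1 Previous results

Elliptic boundary problems satisfy maximal estimates exactly when the Lopatinskii–Shapiro condition holds [ADN]. Without boundary, the subelliptic analogue is also understood. Helffer and Nourrigat proved Rockland's conjecture and conjectured a criterion for general Hörmander vector fields [HN]. Androulidakis, Mohsen and Yuncken proved that criterion [AMY], and Mohsen gave abstract and microlocal versions [Mo2]. The interior function-space theory is in [S1].

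At the boundary, Kohn and Nirenberg obtained smoothness for subelliptic forms [KN]. Sharp Schauder estimates for the Dirichlet problem are due to Jerison on the Heisenberg group [J]. For second-order operators on Carnot groups they are due to Baldi–Citti–Cupini and Banerjee–Garofalo–Munive [BCC, BGM].

Street constructed the adapted function spaces and proved their trace theorems [S2]. He noted that there was no definition of a maximally subelliptic boundary problem extending the elliptic one, and no general sharp theory even for the Dirichlet problem for Hörmander's operator. He has since proved non-sharp subelliptic estimates [S3] and Gaussian heat kernel bounds [S4] for problems defined by coercive forms, with all weights equal to one. I know of no earlier necessary and sufficient condition for general Hörmander vector fields.

### 1.2 Setting

Let $M$ be an $n$-manifold with boundary, carrying Hörmander vector fields with positive integer weights. A boundary point is *non-characteristic* if the least weight $\lambda$ of a field transversal to $\partial M$ is constant near it [S2, §4.2]. Without changing the filtration, we may then assume locally that $M=\{(x',t):t\ge0\}$, that one field is $\partial_t$ with weight $\lambda$, and that the others are tangent to $\partial M$. We extend all fields smoothly across $t=0$.

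A *graded frame* consists of the following data.

- A graded nilpotent Lie algebra $\mathfrak g$ with a homogeneous basis $e_0,\dots,e_D$, weights $d_0=\lambda,d_1,\dots,d_D$ and structure constants $c_{ij}^k$, such that $\mathfrak g_0=\operatorname{span}(e_1,\dots,e_D)$ contains $[\mathfrak g,\mathfrak g]$.
- Spanning vector fields $Y_0=\partial_t,Y_1,\dots,Y_D$ of these weights, generating the bracket filtration, with $Y_1,\dots,Y_D$ tangent to $\partial M$ and

$$[Y_i,Y_j]=\sum_k c_{ij}^kY_k+\sum_{d_k<d_i+d_j}\beta_{ij}^k(x)Y_k,\qquad \beta_{ij}^k\in C^\infty. \tag{1}$$

Frames always exist. Take the free weighted Lie algebra on the given fields, truncated at a large weight, with a basis of brackets. Let $Y_i$ be the corresponding brackets of vector fields, and remove the $\partial_t$-component from those of weight $>\lambda$. At interior points we drop the requirements involving $\partial M$, and all boundary terms below.

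A word $\alpha$ has a weight $|\alpha|$ and a length $\operatorname{len}\alpha$. We consider

$$P=\sum_{|\alpha|\le m}p_\alpha Y^\alpha,\qquad B_i=\sum_{|\alpha|\le m_i}b_{i\alpha}Y^\alpha ,$$

where $m\geq1$ and the coefficients are smooth, possibly rectangular, matrices. There are finitely many boundary operators $B_i$, possibly none. Put $m_*=\max(0,\max_i m_i)$.

**Model operators.** Let $G\supset G_0$ be the simply connected groups of $\mathfrak g\supset\mathfrak g_0$. Write $g=k\exp(te_0)$ with $k\in G_0$, and put $G_+=\{t\ge0\}$. Dilations are written $r\cdot g$. Left- and right-invariant fields are $L_v$ and $R_v$. At a point $x_0$ set

$$P^0=\sum_{|\alpha|=m}p_\alpha(x_0)L^\alpha,\qquad B_i^0=\sum_{|\alpha|=m_i}b_{i\alpha}(x_0)L^\alpha .$$

If $\pi$ is a unitary representation of $G_0$, the fields act on functions $\pi(k)f(t)$ by

$$L_{e_0}^\pi=\partial_t,\qquad L_v^\pi=d\pi(e^{t\operatorname{ad}e_0}v)\quad(v\in\mathfrak g_0).$$

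This turns $P^0,B_i^0$ into ordinary differential operators $P^\pi,B_i^\pi$ with operator coefficients.

**Two cones.** Put $Y^r_v=\sum r^{d_i}v_iY_i$ and $\mathfrak h_{x,r}=\{v\in\mathfrak g:Y_v^r(x)=0\}$. Consider Grassmannian limits of $\mathfrak h_{x_\nu,r_\nu}$ with $x_\nu\to x_0$ and $r_\nu\to0$.

- Let $\mathcal H$ be the set of limits with $t(x_\nu)/r_\nu^\lambda\to+\infty$, and let $\Gamma=\bigcup_{\mathcal H}\mathfrak h^\perp\subset\mathfrak g^*$.
- Let $\mathcal H_\partial$ be the set of limits with $x_\nu\in\partial M$. These lie in $\mathfrak g_0$. Let $\Gamma_\partial=\bigcup_{\mathcal H_\partial}\mathfrak h^\perp\subset\mathfrak g_0^*$.

Write $\pi_\xi$ for Kirillov's representation. Our conditions at $x_0$ are:

**(R)** For every $\xi\in\Gamma\setminus0$, the operator $d\pi_\xi(P^0)$ is injective on smooth vectors.

**(L)** For every $\xi\in\Gamma_\partial\setminus0$ and $\pi=\pi_\xi$, the problem
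$$P^\pi f=0\ \text{ on }[0,\infty),\qquad (B_i^\pi f)(0)=0\ \text{ for all }i$$
has no nonzero Schwartz solution with components in the smooth vectors of $\pi$.

**Spaces.** Let $\mathscr A^s$ be one of the spaces of [S2]: either $\mathscr B^s_{p,q}$ with $1<p\le\infty$, $1\le q\le\infty$, or $\mathscr F^s_{p,q}$ with $1<p<\infty$, $1<q\le\infty$. Its trace space is $\partial\mathscr A^s=\mathscr B^{s-\lambda/p}_{p,\tilde q}(\partial M)$, where $\tilde q=q$ or $\tilde q=p$ respectively. Call $s$ *admissible* if $s>m_*+\lambda/p$. This is the range in which the trace theorem defines the boundary values $B_iu$. Put $H^s=\mathscr B^s_{2,2}$.

### 1.3 Results

The maximal estimate is

$$\|u\|_{\mathscr A^s}\le C\Big(\|Pu\|_{\mathscr A^{s-m}}+\sum_i\|B_iu\|_{\partial\mathscr A^{s-m_i}}+\|u\|_{L^p}\Big). \tag{2}$$

**Theorem A.** *Let $x_0$ be an interior point or a non-characteristic boundary point. The following are equivalent.*

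*(a) Conditions (R) and (L) hold at $x_0$.*

*(b) For some admissible $s\ge m$ and some neighbourhood $U$ of $x_0$ in $M$, (2) holds with $\mathscr A^s=H^s$ for all $u\in C_c^\infty(U)$.*

*(c) There is a neighbourhood $U$ of $x_0$ on which the following holds for every scale $\mathscr A$ and all admissible $s_0\le s$. On any open subset of $U$,*
$$u\in\mathscr A^{s_0}_{\rm loc},\quad Pu\in\mathscr A^{s-m}_{\rm loc},\quad B_iu\in\partial\mathscr A^{s-m_i}_{\rm loc}\quad\Longrightarrow\quad u\in\mathscr A^s_{\rm loc}.$$
*Moreover, (2) holds for $u\in\mathscr A^s$ supported in any fixed compact subset of $U$.*

Thus one $L^2$ estimate implies all the $L^p$ estimates ($\mathscr F^s_{p,2}$) and all the Schauder estimates ($\mathscr B^s_{\infty,\infty}$). Condition (a) is open and does not depend on the frame. No equiregularity, coercivity or variational structure is assumed. In the elliptic case, (L) is the Lopatinskii–Shapiro condition. At interior points, $\Gamma$ is the Helffer–Nourrigat cone.

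Unlike in the elliptic case, $P$ need not be hypoelliptic across the boundary (Example 2). This is why $\Gamma$ uses only points far from $\partial M$ at the given scale.

**Corollary B.** *Let $M$ be compact, with non-characteristic boundary of constant weight $\lambda$. Then (R) and (L) hold everywhere if and only if*
$$(P,B):\mathscr A^s\to\mathscr A^{s-m}\times\prod_i\partial\mathscr A^{s-m_i}$$
*has finite-dimensional kernel and closed range for all scales and all admissible $s$. The kernel then consists of smooth functions.*

**Corollary C.** *Let $P=\sum_{j\ge1}X_j^2+X_0+c$ be any Hörmander operator, where $X_0$ has weight 2 and the other fields have weight 1. At a non-characteristic point, (c) holds for:*

1. *the Dirichlet problem;*
2. *every oblique derivative problem $B=\sum_{j\ge1}\beta_jX_j+\beta_0$, with $\sum_{j\ge1}\beta_jX_j$ real and transversal;*
3. *the problem with no boundary condition, if $\lambda=2$ and $X_0$ points inward.*

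**Corollary D.** *Let $M$ be as in Corollary B. Let $\mathcal Q$ be maximally subelliptic of degree $\kappa$ on an ambient manifold, in the sense of [S2]. Then the Dirichlet problem for $\mathcal Q^*\mathcal Q+1$, with $B_i=\partial_t^i$ for $0\le i<\kappa/\lambda$, is an isomorphism between the spaces of Corollary B for every admissible $s$.*

We do not treat characteristic points, and we do not claim a finite-dimensional cokernel outside Corollary D.

The proof uses no parametrix. We prove a Liouville theorem from (R) and (L), and deduce (2) by blow-up. We borrow scaling from Simon [Si], lifting from Rothschild–Stein [RS], induction over central directions from [HN], and limits of isotropy spaces from Mohsen [Mo1]. We also use Shnol's idea of averaging a solution of polynomial growth.

## 2. Quoted results

**Geometry** ([NSW], [S1, Ch. 3], [S2, §§4.3, 5.4]). For small $r$ there are charts $\Psi_{x,r}$ on the unit cube, centred at $x$, with the following properties. The image lies in the control ball $B(x,r)$, and the image of the half-size cube contains $B(x,cr)$. The Jacobian is comparable to $|B(x,r)|$. The pullbacks of $Y_i^r=r^{d_i}Y_i$ are bounded in $C^\infty$ and span uniformly.

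The balls are doubling, and the one-sided and two-sided metrics and volumes are comparable. Put $V=\ell^q(L^p)$ for $\mathscr B$, put $V=L^p(\ell^q)$ for $\mathscr F$, and put $V'=\ell^{\tilde q}(L^p(\partial M))$. By the Fefferman–Stein inequality, the uncentred maximal operators $\mathcal M$ on $M$ and $\mathcal M'$ on $\partial M$ are bounded on $V$ and $V'$.

**Function spaces** ([S2, §5 and Theorem 6.1]). An *elementary family* $(E_k)_{k\ge0}$ has smooth kernels that vanish to infinite order at $y\in\partial M$. For every $A$ they satisfy
$$|E_k(x,y)|\lesssim(1+2^k\rho(x,y))^{-A}\,|B(x,2^{-k}+\rho(x,y))|^{-1},$$
where $\rho$ is the control metric. We use the following facts, on $M$ and on $\partial M$.

**(F1)** Applying $2^{-k|\alpha|}Y^\alpha$ in either variable gives another elementary family. For every $\ell$ there are elementary families such that
$$E_k=\sum_{\operatorname{len}\alpha\le\ell}2^{-k\sigma(\alpha)}Y^\alpha E_{k,\alpha}=\sum_{\operatorname{len}\alpha\le\ell}2^{-k\sigma(\alpha)}E'_{k,\alpha}Y^\alpha,\qquad\sigma(\alpha)\ge\max(\ell,|\alpha|).$$

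**(F2)** There is an elementary family with $f=\sum D_kf$ for $f$ supported near $x_0$, and $\|f\|_{\mathscr A^s}=\|(2^{ks}D_kf)\|_V$. For $f\in\mathscr A^s$, every elementary family satisfies $\|(2^{ks}E_kf)\|_V\lesssim\|f\|_{\mathscr A^s}$. If $s>0$, finiteness of the norm implies membership. If $q<\infty$, the series converges in norm.

**(F3)** Operators of weight $\le d$ map $\mathscr A^s\to\mathscr A^{s-d}$. The trace maps $\mathscr A^s\to\partial\mathscr A^s$ for $s>\lambda/p$. Also $\mathscr F^0_{p,2}=L^p$.

**Representations.** Let $K$ be $G$ or $G_0$, with Lie algebra $\mathfrak k$.

**(H1)** ([CG, CGG], with [Br].) For a connected subgroup $H$, the representation $L^2(H\backslash K)$ is weakly equivalent to $\{\pi_\xi:\xi\in\mathfrak h^\perp\}$. For $\xi\in\mathfrak g^*$, the restriction of $\pi_\xi$ to $G_0$ weakly contains $\pi_{\xi|\mathfrak g_0}$. For $\xi\in\mathfrak g_0^*$, the representation $\operatorname{Ind}_{G_0}^G\pi_\xi$ is a direct integral of representations $\pi_{\xi'}$ with $\xi'$ extending $\xi$.

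**(H2)** For a closed coadjoint-invariant set $\Lambda\subset\mathfrak k^*$, let $j(\Lambda)$ be the set of $\varphi\in\mathcal S(K)$ such that $\varphi=\psi*\varphi$ for some $\psi\in\mathcal S(K)$ with $\pi_\xi(\psi)=0$ for all $\xi\in\Lambda$. If $\xi\notin\Lambda$, then $\pi_\xi(\varphi)\ne0$ for some $\varphi\in j(\Lambda)$. This follows from Brown's theorem and the Dixmier–Hulanicki functional calculus [Br, Di, Hu]; see [BL, §1].

**(H3)** If an irreducible $\pi$ is weakly contained in $\varrho$, each normalized diagonal matrix coefficient of $\pi$ is a locally uniform limit of such coefficients of $\varrho$ [BHV, App. F]. For $f_0\ne0$, the space $\pi(C_c^\infty(K))f_0$ is dense in the Fréchet space of smooth vectors [Po].

## 3. Lifting

Use coordinates $g=\exp(v)\exp(te_0)$ with $v\in\mathfrak g_0$, and boxes $\mathbb B_R=\{|v_i|<R^{d_i},\,|t|<R^\lambda\}$. Put
$$\Phi_{x,r}(g)=e^{tY_0^r}e^{Y_v^r}x=\Phi_{x,1}(r\cdot g).$$
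For $x\in\partial M$, this maps $G_0$ locally into $\partial M$, and the normal coordinate of $\Phi_{x,r}(g)$ is $r^\lambda t$. The next lemma also holds for the pair $(G_0,\partial M)$.

**Lemma 1.** *There are vector fields $\tilde Y_v^r,\tilde R^r_v$ on $\mathbb B_{c/r}$, linear in $v\in\mathfrak g$, with the following properties, uniformly in $x$.*

1. *$d\Phi_{x,r}(\tilde Y_v^r)=Y_v^r$, and $d\Phi_{x,r}(\tilde R_v^r)=0$ for $v\in\mathfrak h_{x,r}$.*
2. *The fields are the pullbacks under $g\mapsto r\cdot g$ of fields $\tilde Y_{r\cdot v},\tilde R_{r\cdot v}$ that are smooth in $(x,g)$ near $g=e$. They converge to $L_v,R_v$ in $C^\infty_{\rm loc}$ as $r\to0$.*
3. *On $\mathbb B_R$, for $r\le r(R)$, and with constants independent of $R$,*

$$|L^\beta(f\circ\Phi_{x,r})|\lesssim\sum_{\operatorname{len}\alpha\le\operatorname{len}\beta}r^{\max(|\alpha|,|\beta|)}\,|Y^\alpha f|\circ\Phi_{x,r}, \tag{3}$$

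$$\frac1{|\mathbb B_R|}\int_{\mathbb B_R}|f|\circ\Phi_{x,r}\lesssim\frac1{|B(x,CRr)|}\int_{B(x,CRr)}|f|. \tag{4}$$

*Proof.* By (1), the structure functions of the $Y_i^r$ are smooth up to $r=0$, where they equal $c_{ij}^k$. Hence the differential of $e^{Y_w^r}$ sends $Y_v^r(x)$ to $Y^r_{Av}(e^{Y_w^r}x)$, where $A=A(x,r,w)$ solves a linear ODE whose coefficients are these structure functions. So $A$ is smooth up to $r=0$, and $A(x,0,w)=\operatorname{Ad}\exp(-w)$.

Duhamel's formula for the derivative of a flow now gives
$$d\Phi_{x,r}(L_{e_i})=\sum_ka_{ik}(x,r,g)Y_k^r,$$
with $a$ smooth up to $r=0$. At $r=0$ the same formulas compute the fields on $G$ itself, so $a(x,0,g)=I$. Inverting $a$ defines $\tilde Y^r$.

Let $A(g)$ be the matrix just constructed for the composite map $x\mapsto\Phi_{x,r}(g)$. It tends to $\operatorname{Ad}g^{-1}$. Put $\tilde R^r_v(g)=\tilde Y^r_{A(g)v}(g)$. These constructions commute with dilations, which proves 1 and 2.

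Iteration gives $L^\beta(f\circ\Phi_{x,r})=\sum c_{\alpha\beta}(x,r,g)\,r^{|\alpha|}(Y^\alpha f)\circ\Phi_{x,r}$. The $c_{\alpha\beta}$ converge to constants as $r\to0$, and they equal $r^{|\beta|-|\alpha|}c_{\alpha\beta}(x,1,r\cdot g)$. This proves (3).

On a fixed small box, the maps $\Psi_{x,r}^{-1}\Phi_{x,r}$ are bounded in $C^\infty$ and are uniformly submersive. They therefore push Lebesgue measure forward to uniformly bounded densities. Rescaling gives (4). ∎

For $T>0$, let $\Gamma_T$ be the closure of $\{\xi\circ\operatorname{Ad}\exp(\tau e_0):\xi\in\Gamma_\partial,\ \tau\ge T\}$.

**Lemma 2.** *The sets $\mathcal H$ and $\mathcal H_\partial$ are compact families of subalgebras. They are invariant under dilations, and under $\operatorname{Ad}G$ and $\operatorname{Ad}G_0$ respectively. If $x_0\in\partial M$, $\xi\in\mathfrak g^*$ and $\xi|_{\mathfrak g_0}\in\bigcap_T\Gamma_T$, then $\xi\in\Gamma$. In particular $\mathfrak g_0^\perp\subset\Gamma$.*

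*Proof.* Compactness follows by a diagonal argument, and dilation invariance by replacing $r_\nu$ with $cr_\nu$. Suppose $\mathfrak h_{x_\nu,r_\nu}\to\mathfrak h$. The matrices $A(g)$ show that moving $x_\nu$ to $\Phi_{x_\nu,r_\nu}(g)$ changes the limit to $\operatorname{Ad}(g^{-1})\mathfrak h$. By tangency and Gronwall's inequality, this move preserves the condition $t(x_\nu)/r_\nu^\lambda\to\infty$.

For $w\in\mathfrak h$, choose $w_\nu\in\mathfrak h_{x_\nu,r_\nu}$ tending to $w$. The flow of $Y^{r_\nu}_{w_\nu}$ fixes $x_\nu$, so $\operatorname{Ad}\exp(-w)$ preserves $\mathfrak h$. Thus $\mathfrak h$ is a subalgebra.

Finally, let $\mathfrak h_\nu\in\mathcal H_\partial$ and $\tau_\nu\to\infty$. By a diagonal argument, every limit of $\operatorname{Ad}\exp(-\tau_\nu e_0)\mathfrak h_\nu$ belongs to $\mathcal H$, and it lies in $\mathfrak g_0$. Every element of $\bigcap_T\Gamma_T$ annihilates such a limit. ∎

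## 4. A Liouville theorem

Assume (R) and (L). A locally integrable function is *tempered* if its $L^1$ norm on $\mathbb B_R$ grows at most polynomially. For a Schwartz function $\varphi$ on $G$ or $G_0$, put $\varphi\cdot u(g)=\int\varphi(k)u(kg)\,dk$. We use three classes. Each consists of the tempered functions on $\Omega$ such that $\varphi\cdot u=0$ for all $\varphi\in\mathcal J$.

| Class | $\Omega$ | $K$ | $\mathcal J$ |
|---|---|---|---|
| $\mathcal C$ | $G$ | $G$ | $j(\Gamma)\subset\mathcal S(G)$ |
| $\mathcal C_\infty$ | $G$ | $G$ | $\bigcup_Tj(\Gamma_T)\subset\mathcal S(G_0)$ |
| $\mathcal C_\partial$ | $G_+$ | $G_0$ | $j(\Gamma_\partial)\subset\mathcal S(G_0)$ |

They have the following properties.

**(C1)** Each class is a vector space, invariant under dilations, left $K$-translations, and rapidly decreasing averages of these translations. It is closed under locally uniform limits with a common polynomial bound. It contains all polynomials: the function $\psi$ in (H2) has integral zero, so its action lowers the weighted degree, while $\varphi\cdot u=\varphi\cdot(\psi\cdot u)$.

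**(C2)** A tempered function that is left-invariant under $H=\exp\mathfrak h$ belongs to $\mathcal C$ if $\mathfrak h\in\mathcal H$, and to $\mathcal C_\partial$ if $\mathfrak h\in\mathcal H_\partial$. Indeed, by (H1), $\psi$ acts as zero on $L^2(H\backslash K)$, so its push-forward to $H\backslash K$ vanishes.

**(C3)** An irreducible representation of $K$ that annihilates $\mathcal J$ has its parameter in $\Gamma$ for the first two classes, and in $\Gamma_\partial$ for the third. This follows from (H2), together with (H1) and Lemma 2 in the case of $\mathcal C_\infty$.

**(C4)** If $u_\nu\in\mathcal C_\partial$, $t(g_\nu)\to\infty$, and $u_\nu(g_\nu\,\cdot)\to v$ as in (C1), then $v\in\mathcal C_\infty$. Indeed, $j(\Gamma_T)$ annihilates $u_\nu(g_\nu\,\cdot)$ once $t(g_\nu)\ge T$.

A member $u$ of a class is a *solution* if $P^0u$ is a polynomial in the interior. On $G_+$ we also require that each $B_i^0u$ be locally integrable up to the boundary, and that $\varepsilon^{-1}\int_0^\varepsilon B_i^0u(\cdot,t)\,dt$ converge in $L^1_{\rm loc}(G_0)$ to a polynomial along some sequence $\varepsilon\to0$.

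**Theorem 3.** *Every solution is a polynomial.*

*Proof.* We prove this first for the two classes on $G$, and then for $\mathcal C_\partial$, using the result on $G$. The arguments are written together.

**Step 0: smoothing.** It suffices to treat $\varphi\cdot u$ for $\varphi\in C_c^\infty(K)$, since the growth of $u$ bounds the degree independently of $\varphi$. On $G$, this function is smooth and each of its derivatives has polynomial growth. The same is true on $G_+$, as follows.

Since $\mathfrak g_0^\perp\subset\Gamma$, condition (R) implies that $l=m/\lambda$ is an integer and that the coefficient of $\partial_t^l$ in $P^0$ is injective. So the tangentially smooth function $\varphi\cdot u$ satisfies an equation
$$\partial_t^lu+\sum_{i<l}\partial_t^iT_iu=\text{polynomial},$$
where the $T_i$ are tangential operators with polynomial coefficients. Integrate $l$ times in $t$. The constants of integration are determined by moments over $0<t<1$, so they are smooth in $k$ with polynomially bounded derivatives. The resulting identity gives continuity and polynomial bounds for all tangential derivatives. Differentiating it gives the same for $t$-derivatives. The boundary conditions then hold classically.

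**Step 1: induction.** Order $e_1,\dots,e_D$ by decreasing weight and put $e_0$ last. This gives a chain of graded ideals $0=\mathfrak n_0\subset\mathfrak n_1\subset\dots\subset\mathfrak k$, with $\mathfrak n_{i+1}=\mathfrak n_i+\mathbb RZ$ and $[\mathfrak g,Z]\subset\mathfrak n_i$. We prove by downward induction:

$(*_i)$ *A solution for which $L_vu$ is a polynomial for all $v\in\mathfrak n_i$ is a polynomial.*

Smoothing preserves this hypothesis. If $\mathfrak n_i=\mathfrak k$, all high derivatives of $u$ vanish, so $u$ is a polynomial. On $G_+$ this uses the equation to control $\partial_t^lu$.

Assume $(*_{i+1})$, and let $u$ be a smoothed solution as in $(*_i)$. For $\hat\theta\in C_c^\infty(\mathbb R\setminus0)$, put
$$u_\theta(g)=\int\theta(z)\,u(\exp(zZ)g)\,dz.$$
It suffices to show that every $u_\theta$ vanishes. In that case $R_Z^au=0$ for some $a$. Each $w=R_Z^bu$ satisfies the hypothesis of $(*_i)$, and $R_Zw-L_Zw$ is a polynomial because $[\mathfrak g,Z]\subset\mathfrak n_i$. So $(*_{i+1})$ shows successively that $R_Z^{a-1}u,\dots,u$ are polynomials.

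Suppose then that $u_\theta\ne0$, and rename it $u$. Since all moments of $\theta$ vanish,
$$P^0u=0,\qquad B_i^0u|_{G_0}=0,\qquad L_vu=0\quad(v\in\mathfrak n_i). \tag{5}$$
In particular, left and right translations by $\exp(zZ)$ agree on $u$. The spectrum of $u$ in $z$ is compact and avoids $0$. So there are Schwartz functions $\theta_0,\theta_1$ with all moments zero such that
$$u=\int\theta_0(z)\,u(\cdot\exp zZ)\,dz,\qquad L_Zu=\int\theta_1(z)\,u(\cdot\exp zZ)\,dz. \tag{6}$$

**Step 2: derivative bounds.** Fix a symmetric subadditive homogeneous norm [HS] and put $\langle g\rangle=1+|g|$. Let $\ell$ be a large integer and $\sigma=\ell+\frac12$. Let $\operatorname{osc}_u(g,r)$ be the distance in $L^\infty(\Omega\cap g\mathbb B_r)$ from $u$ to the polynomials of weighted degree $\le\ell$. For $g_0\in\Omega$ put
$$w(g)=\langle g_0^{-1}g\rangle^{-A},\qquad \mathfrak m=\sup w|u|,\qquad S=\sup_{g\in\Omega,\ r\le1}w(g)\,r^{-\sigma}\operatorname{osc}_u(g,r).$$
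For all large $A$ these are finite, by Taylor's formula. We claim that $S\le C\mathfrak m$, uniformly in $g_0$.

Otherwise $S_\nu/\mathfrak m_\nu\to\infty$ along a sequence of centres $g_0$. Choose $(g_\nu,r_\nu)$ attaining at least $S_\nu/2$. Then $r_\nu\to0$. Put
$$v_\nu(h)=w_\nu(g_\nu)S_\nu^{-1}r_\nu^{-\sigma}\,u(g_\nu(r_\nu\cdot h))-Q_\nu(h),$$
where $Q_\nu$ is a best approximating polynomial on the unit box. Then
$$\operatorname{osc}_{v_\nu}(e,1)\ge\tfrac12,\qquad\operatorname{osc}_{v_\nu}(h,\rho)\le\langle r_\nu\cdot h\rangle^A\rho^\sigma\quad(\rho\le1/r_\nu),$$
and $\operatorname{osc}_{v_\nu}(e,\rho)\lesssim\rho^{\sigma+A}$ for $\rho\geq1/r_\nu$.

Compare approximating polynomials at consecutive dyadic radii, as in Campanato's lemma. This gives $|v_\nu(h)|\lesssim\langle h\rangle^{\sigma+A}$ everywhere, and $|v_\nu(h)|\lesssim\langle h\rangle^\sigma$ for $|h|\le1/r_\nu$. It also gives locally uniform bounds on $L^\alpha v_\nu$ for $|\alpha|\le\ell$. So a subsequence converges locally uniformly, together with its derivatives of weight $\le\ell-\max d_i$.

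On $G_+$, the domain of $v_\nu$ is $\{t\ge-\tau_\nu\}$, where $\tau_\nu=t(g_\nu)/r_\nu^\lambda$. If $\tau_\nu\to\infty$, the limit $v$ is a solution in $\mathcal C_\infty$, and hence a polynomial. If $\tau_\nu$ is bounded, translate by $\exp(\tau_\nu e_0)$ so that the domain is $G_+$.

In that last case, and whenever $\Omega=G$, the limit is a solution in the original class, and its $\mathfrak n_i$-derivatives are polynomials. By (6), $\operatorname{osc}_{L_Zu}(g,r)\lesssim Sr^\sigma/w(g)$. Hence $L_Zv_\nu$ has oscillation $O(r_\nu)$ on each fixed box, so $L_Zv$ is a polynomial. By $(*_{i+1})$, $v$ is a polynomial.

In every case, the growth bound forces $v$ to have weighted degree $\le\ell$. This contradicts $\operatorname{osc}_{v_\nu}(e,1)\ge\frac12$, and proves the claim. The same dyadic comparison now gives
$$\sup w|L^\alpha u|\le C\mathfrak m\qquad(|\alpha|\le\ell). \tag{7}$$

**Step 3: concentration near the boundary.** On $G_+$, the points $g$ with $w(g)|u(g)|\ge\mathfrak m/2$ have $t(g)$ bounded, uniformly in $g_0$. Otherwise, by (7) and (C4), the functions $w_\nu(g_\nu)\mathfrak m_\nu^{-1}u(g_\nu\,\cdot)$ would have a subsequence converging to a nonzero solution in $\mathcal C_\infty$. That limit would be a polynomial satisfying the first identity in (6), which is impossible.

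By (7), $w|u|\gtrsim\mathfrak m$ on a half-box of fixed size at such a point $g$. Thus for all $\alpha$ and $A$ there are $C,T$ such that
$$|L^\alpha u(g_0)|^2\le C\int_{0\le t(h)\le T}|u(h)|^2\langle g_0^{-1}h\rangle^{-2A}\,dh. \tag{8}$$
When $\Omega=G$, the same estimate holds with the integral taken over $G$.

**Step 4: a unitary representation.** We write the argument for $G_+$. For $G$, omit the variable $t$. Put $w_R(k)=(1+|k|/R)^{-A_0}$ for $R\geq1$, with $A_0$ so large that
$$c_R=\int_\Omega|u(k,t)|^2\,w_R(k)(1+t)^{-A_0}\,dk\,dt<\infty .$$
We have $w_R(kk')\le w_R(k)\langle k'\rangle^{A_0}$. If $g_0=(k,t)$ and $h=(k',t')$ with $t'\le T$, then $\langle k^{-1}k'\rangle+t^{1/\lambda}\lesssim_T\langle g_0^{-1}h\rangle$. Integrating (8) with $A$ large therefore gives, for every $a$ and uniformly in $R$,
$$c_R^{-1}\int_K|L^\alpha u(k,t)|^2w_R(k)\,dk\le C_{\alpha,a}(1+t)^{-a}. \tag{9}$$

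Consider the positive definite matrix kernels
$$\mathcal K_R(g,g')=c_R^{-1}\int_Ku(kg)\,u(kg')^*\,w_R(k)\,dk .$$
By (9), each derivative of $\mathcal K_R$ has a polynomial bound independent of $R$. So a subsequence converges in $C^\infty_{\rm loc}$ as $R\to\infty$. The limit is $K$-invariant, because $w_R(kk')/w_R(k)\to1$ uniformly in $k$.

The limit is therefore the Gram kernel of a smooth map $\mathcal U$ on $\Omega$, whose components span a separable Hilbert space. This space carries a unitary representation $\varrho$ of $K$ with $\mathcal U(kg)=\varrho(k)\mathcal U(g)$. The map $\mathcal U$ inherits (5), (6) and the identities $\varphi\cdot\mathcal U=0$ for $\varphi\in\mathcal J$. Hence $\varrho$ annihilates $\mathcal J$. Also $\varrho$ has no nonzero invariant vector, since $\int\theta_0(z)\varrho(\exp zZ)\,dz=I$ and $\int\theta_0=0$.

Put $f(t)=\mathcal U(\exp te_0)$. By (9), $f$ is Schwartz with values in smooth vectors, and $\int\|f\|^2(1+t)^{-A_0}dt=1$. It solves $P^\varrho f=0$ and $B_i^\varrho f(0)=0$.

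Decompose $\varrho$ as a direct integral of irreducible representations. The Schwartz property amounts to countably many weighted $L^2$ bounds, so it passes to almost every component, as do the equations. Almost every component representation is nontrivial and annihilates $\mathcal J$, since $\mathcal J$ is separable. By (C3) and (L), or by (C3) and (R) when $\Omega=G$, almost every component of $f$ is zero. This is a contradiction. ∎

## 5. From the Liouville theorem to estimates

Assume (a), and fix a scale $\mathscr A$ and admissible $s_0\le s$. Choose $\mu$ with $m_*<\mu<s_0-\lambda/p$, and an integer $N>s+m+m_*+\lambda+3$. Let $D_{k,\alpha}$ come from the first factorization in (F1), with $\ell=N$. On $M$ and on $\partial M$, put
$$a_kf=\sum_{\operatorname{len}\alpha\le N}\big(2^{-k|\alpha|}|Y^\alpha D_kf|+|D_{k,\alpha}f|\big).$$
Let $u\in\mathscr A^{s_0}$ be supported near $x_0$. With $\zeta_j(t)=(1+2^{j\lambda}t)^{-1}$, define

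$$b_l(x')=2^{l\lambda}\int_0^{2^{-l\lambda}}\sum_{k\ge l}2^{(k-l)m_*}a_ku(x',t)\,dt,$$

$$A_j=\sum_{k\le j}2^{-N(j-k)}\mathcal Ma_ku+\sum_{k>j}2^{\mu(k-j)}\big(\mathcal Ma_ku+\zeta_j\mathcal M'b_k\big),$$

$$\Delta_j=\sum_k2^{-N|j-k|}\Big(2^{-jm}\mathcal Ma_k(Pu)+\zeta_j\sum_i2^{-jm_i}\mathcal M'a_k(B_iu)\Big).$$

We measure the oscillation of $u$ at scale $r=2^{-j}$ by
$$\omega_j(x)=\inf_{\deg Q\le N_1}\Big(\int_{\mathbb B_1\cap\Phi_{x,r}^{-1}(M)}|u\circ\Phi_{x,r}-Q|+r^{N+1}\|Q\|\Big).$$
Here $\deg$ is the ordinary degree and $\|Q\|$ is the largest coefficient. The integer $N_1$ depends only on $N$ and the frame, and is fixed in Lemma 5.

**Lemma 4.** *For large $j$, $a_ju\lesssim\mathcal M\omega_j$.*

*Proof.* Let $(E_j)$ be elementary. Use the second factorization in (F1), with $\ell\ge N+1+N_1\max d_i$. We must bound $r^{\sigma(\alpha)}\int e(y)Y^\alpha u(y)\,dy$, where $e=E'_{j,\alpha}(x,\cdot)$ extends smoothly by zero outside $M$.

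Take $\chi\in C_c^\infty(\mathbb B_1\cap\{t<0\})$ with integral one. Let $J(z,g)$ be the Jacobian of $z\mapsto\Phi_{z,r}(g)$, and put $\kappa_z=\chi J\cdot(e\circ\Phi_{z,r})$. Then $\kappa_z=0$ unless $z\in M$. Changing variables and integrating by parts gives
$$\int e\,Y^\alpha u=r^{-|\alpha|}\int_M\int_G(u\circ\Phi_{z,r})\,\big((\tilde Y^r)^\alpha\big)^{\!\top}\kappa_z\,dg\,dz .$$
For each $z$, write $u\circ\Phi_{z,r}=(u\circ\Phi_{z,r}-Q)+Q$, and move the derivatives back onto $Q$ in the second term. By Lemma 1(2),
$$r^{\sigma(\alpha)-|\alpha|}|(\tilde Y^r)^\alpha Q|\lesssim r^{\ell-N_1\max d_i}\|Q\|\le r^{N+1}\|Q\|.$$
The derivatives of $\kappa_z$ satisfy the elementary kernel bound at $(x,z)$. Integrating that bound against $\omega_j(z)$ gives at most $C\mathcal M\omega_j(x)$. ∎

**Lemma 5.** *For every $\varepsilon>0$ there are a neighbourhood $U_\varepsilon$ of $x_0$ and constants $j_\varepsilon,C_\varepsilon$, independent of $u$, such that*
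$$\omega_j\le\varepsilon A_j+C_\varepsilon\Delta_j\quad\text{on }U_\varepsilon,\qquad j\ge j_\varepsilon .$$

*Proof.* Suppose not. After normalization, there are $u_\nu$, points $x_\nu\to x_0$ and scales $r=2^{-j}\to0$, with $j=j_\nu$, such that
$$\omega_j(x_\nu)=1,\qquad A_j(x_\nu)\le1/\varepsilon,\qquad\Delta_j(x_\nu)\to0 .$$
We pass to subsequences freely. Put $\tau_\nu=t(x_\nu)/r^\lambda$.

- If $\tau_\nu\to\infty$, let $y_\nu=x_\nu$ and $\Omega=G$.
- If $\tau_\nu$ converges, let $y_\nu=(x_\nu',0)$ and $\Omega=G_+$. Here $\zeta_j(t(x_\nu))$ is bounded below.

Put $\Phi_\nu=\Phi_{y_\nu,r}$, and assume $\mathfrak h_{y_\nu,r}\to\mathfrak h$. By (4), integrals of pullbacks over boxes are controlled by the maximal functions at $x_\nu$ or $x'_\nu$.

*Compactness.* Let $F_\nu=\sum_{k\le j}(D_ku_\nu)\circ\Phi_\nu$. By (3) and (4), for $\nu$ large depending on $R\geq1$,
$$\|L^\beta F_\nu\|_{L^1(\mathbb B_R\cap\Omega)}\lesssim|\mathbb B_R|\qquad(|\beta|\ge N,\ \operatorname{len}\beta\le N).$$
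By homogeneity, each coordinate derivative of order $N$ is a combination of these $L^\beta$ with polynomial coefficients. The Euclidean Poincaré inequality therefore gives polynomials $Q_\nu$ of degree $<N$ such that $v_{\nu,0}=F_\nu-Q_\nu$ satisfies
$$\|v_{\nu,0}\|_{W^{N,1}(\mathbb B_R\cap\Omega)}\lesssim R^{C(N)}.$$
Since $\|F_\nu\|_{L^1(\mathbb B_1\cap\Omega)}\lesssim r^{-N}$, we also have $\|Q_\nu\|\lesssim r^{-N}$.

For $k\ge1$, put $v_{\nu,k}=(D_{j+k}u_\nu)\circ\Phi_\nu$. For fixed $k$ this is bounded in $W^{N,1}_{\rm loc}$, and its $L^1$ norm on $\mathbb B_R\cap\Omega$ is $O(2^{-\mu k}|\mathbb B_R|)$. By Rellich's theorem, we may assume that every $v_{\nu,k}$ converges in $W^{N-1,1}_{\rm loc}$. Hence
$$v_\nu=u_\nu\circ\Phi_\nu-Q_\nu=\sum_{k\ge0}v_{\nu,k}\longrightarrow v\quad\text{in }L^1_{\rm loc}(\Omega).$$
The limit is tempered, with a growth exponent depending only on $N$ and the frame.

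*The subtracted polynomials.* Taylor's formula gives the following fact.

(T) If $f_\nu$ is bounded in $C^\infty$ near $e$ and $a\geq0$ is an integer, then $r^{-a}f_\nu(r\cdot g)$ is a polynomial of degree $\le a$ plus a term tending to zero locally uniformly.

The $Q_\nu$ have this form, with $a=N+N\max d_i$. The form is preserved by the lifted fields and by multiplication by pullbacks of smooth functions.

Write $h_\nu\equiv0$ if $h_\nu$ is a polynomial of bounded degree plus a term tending to zero in distributions. A distributional limit of such a sequence is a polynomial. Let $\tilde P_\nu,\tilde B_{i,\nu}$ be the lifts of $r^mP$ and $r^{m_i}B_i$. They converge to $P^0$ and $B_i^0$. By (T), $\tilde P_\nu Q_\nu\equiv0$ and $\tilde B_{i,\nu}Q_\nu|_{G_0}\equiv0$.

*The class of $v$.* For $w\in\mathfrak h$, choose $w_\nu\in\mathfrak h_{y_\nu,r}$ tending to $w$. Then $\tilde R^r_{w_\nu}v_\nu=-\tilde R^r_{w_\nu}Q_\nu\equiv0$, so $R_wv$ is a polynomial. Consequently $c(h,g)=v(hg)-v(g)$ is a polynomial on $H\times\Omega$.

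A Malcev basis through $\mathfrak h$ gives a polynomial diffeomorphism $(h,y)\mapsto h\gamma(y)$ from $H\times\mathbb R^n$ onto $G$, with polynomial inverse [CG]. Define the polynomial $Q(h\gamma(y))=c(h,\gamma(y))$. By the cocycle identity for $c$, the function $v-Q$ is $H$-invariant. By (C1) and (C2), $v$ belongs to $\mathcal C$ or $\mathcal C_\partial$.

*The equation.* Let $f=Pu_\nu$. Since $\Delta_j(x_\nu)\to0$, the Poincaré argument gives $r^m\sum_{k\le j}(D_kf)\circ\Phi_\nu\equiv0$. For $k>j$ and an interior test function $\phi$, (F1) and integration by parts give
$$|\langle(D_kf)\circ\Phi_\nu,\phi\rangle|\lesssim_\phi2^{-N(k-j)}\mathcal Ma_kf(x_\nu).$$
Hence $r^mf\circ\Phi_\nu\equiv0$. So $\tilde P_\nu v_\nu\equiv0$, and $P^0v$ is a polynomial. When $\Omega=G_+$, the same argument on $\partial M$ shows that the trace $h_\nu^\partial$ of $h_\nu=\tilde B_{i,\nu}v_\nu$ satisfies $h_\nu^\partial\equiv0$.

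*The boundary condition.* Put $h_{\nu,k}=\tilde B_{i,\nu}v_{\nu,k}$. For fixed $k$, these functions and their traces converge in $L^1_{\rm loc}$. For $k\ge1$ we have $|h_{\nu,k}|\lesssim2^{km_*}(a_{j+k}u_\nu)\circ\Phi_\nu$. Since $\mu>m_*$, it follows that $h_\nu\to B_i^0v$ in $L^1_{\rm loc}(G_+)$. By (F2) and (F3), applied with a slightly smaller $s_0$ and $q=2$, we also have $h_\nu^\partial=\sum_kh_{\nu,k}(\cdot,0)$.

For $k\ge1$, the one-dimensional Sobolev inequality gives
$$\sup_{0\le t\le2^{-k\lambda}}\big(|h_{\nu,k}|+2^{-k\lambda}|\partial_th_{\nu,k}|\big)\lesssim2^{km_*}\,b_{j+k}\circ\Phi_\nu .$$
The right side has $L^1(\mathbb B_R\cap G_0)$ norm $O_R(2^{-k\delta})$, where $\delta=\mu-m_*>0$. So $h_\nu^\partial$ converges in $L^1_{\rm loc}$, necessarily to a polynomial. Moreover,
$$\Big\|2^{l\lambda}\!\int_0^{2^{-l\lambda}}\!\!h_\nu\,dt-h_\nu^\partial\Big\|_{L^1(\mathbb B_R\cap G_0)}\lesssim_R\ \sum_{0\le k<l}2^{-(l-k)\lambda}2^{-k\delta}+2^{-l\delta}.$$
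Here the term $k=0$ uses the $W^{N,1}$ bound. The terms $0<k<l$ use the bound on $\partial_th_{\nu,k}$. For $k\ge l$, the traces have just been bounded, and the sum of the averages is $O(2^{lm_*}b_{j+l}\circ\Phi_\nu)$ by the definition of $b_{j+l}$. Letting $\nu\to\infty$ and then $l\to\infty$ shows that $v$ is a solution.

*Conclusion.* By Theorem 3, $v$ is a polynomial, of degree bounded in terms of $N$ and the frame. If $\Omega=G$, the choice $Q=Q_\nu+v$ shows that $\omega_j(x_\nu)\to0$.

If $\Omega=G_+$, write $\Phi_{x_\nu,r}=\Phi_\nu\circ\Theta_\nu$, where $\Theta_\nu$ follows the corresponding lifted flows from $\exp(\tau_\nu e_0)$. The maps $\Theta_\nu$ converge smoothly to a left translation. By Lemma 1(2) and (T), $(Q_\nu+v)\circ\Theta_\nu$ is a polynomial of bounded degree and norm $O(r^{-N})$, plus $o(1)$. Again $\omega_j(x_\nu)\to0$.

Taking $N_1$ larger than these degree bounds gives a contradiction in both cases. ∎

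**Proposition 6.** *There is a neighbourhood of $x_0$, depending on $\mathscr A,s_0,s$, with the following property. If $u\in\mathscr A^{s_0}$ is supported in it, $Pu\in\mathscr A^{s-m}$ and $B_iu\in\partial\mathscr A^{s-m_i}$, then $u\in\mathscr A^s$ and (2) holds.*

*Proof.* We use two inequalities for nonnegative sequences:

$$\Big\|\Big(2^{k\lambda(1-1/p)}\!\int_0^{2^{-k\lambda}}\!\!F_k\,dt\Big)\Big\|_{V'}\lesssim\|(F_k)\|_V,\qquad\|(\zeta_kh_k)\|_V\lesssim\|(2^{-k\lambda/p}h_k)\|_{V'}. \tag{10}$$

For $V=\ell^q(L^p)$, they follow from Hölder's inequality and $\|\zeta_k\|_p\approx2^{-k\lambda/p}$. For $V=L^p(\ell^q)$, the first is Hardy's inequality applied to $\sup_kF_k$. For the second, bound $\ell^q$ by $\ell^1$ and split into slabs $t\approx2^{-l\lambda}$. Then apply Young's inequality with the summable kernel $2^{(k-l)\lambda/p}\min(1,2^{(l-k)\lambda})$.

For an integer $J$, put
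$$\varpi_k=\min(2^{ks},\,2^{J(s-s_0)}2^{ks_0}),\qquad X=\|(\varpi_ka_ku)\|_V .$$
Then $X<\infty$ by (F2), and $2^{s_0}\le\varpi_{k+1}/\varpi_k\le2^s$. Since $s_0>m_*$, the first inequality in (10) gives $\|(\varpi_k2^{-k\lambda/p}b_k)\|_{V'}\lesssim X$. Now use $N>s$, $\mu<s_0-\lambda/p$, the maximal inequalities, and the second inequality in (10). We obtain
$$\|(\varpi_jA_j)\|_V\lesssim X,\qquad\|(\varpi_j\Delta_j)\|_V\lesssim\mathcal D:=\|Pu\|_{\mathscr A^{s-m}}+\sum_i\|B_iu\|_{\partial\mathscr A^{s-m_i}}.$$

Suppose $u$ is supported in a fixed compact neighbourhood of $x_0$ inside $U_\varepsilon$. Then $\omega_j$ vanishes outside $U_\varepsilon$ for large $j$. For the finitely many other $j$, use $a_ju\lesssim\mathcal Mu$. Lemmas 4 and 5 give
$$X\le C_0\varepsilon X+C'_\varepsilon(\mathcal D+\|u\|_p).$$
Here $C_0$ is independent of $\varepsilon$, and both constants are independent of $J$. Take $\varepsilon=1/(2C_0)$, absorb the first term, and let $J\to\infty$. Then (F2) gives the result. ∎

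## 6. Necessity, and the proof of Theorem A

**Lemma 7.** *Suppose $\mathfrak h_{x_\nu,r_\nu}\to\mathfrak h$. Every compact subset of $H\backslash G$ has a neighbourhood on which, along a subsequence, there are embeddings $\iota_\nu$ into $\mathbb R^n$ with the following properties.*

- *The images shrink to $\lim x_\nu$, and $\iota_\nu^*Y_i^{r_\nu}\to L_{e_i}$ smoothly.*
- *Suitable constant multiples of $\iota_\nu^*dx$ converge to the invariant measure.*
- *If $x_\nu\in\partial M$, then $t\circ\iota_\nu=r_\nu^\lambda t$.*

*Proof.* On a fixed small box, the maps $\Psi_{x_\nu,r_\nu}^{-1}\Phi_{x_\nu,r_\nu}$ converge along a subsequence to a submersion $\hat\Phi$. It carries $L_v$ to the limit $\hat Y_v$ of the rescaled fields, and $\hat Y_v(0)=0$ exactly when $v\in\mathfrak h$. By uniqueness of flows, $\hat\Phi(hg)=\hat\Phi(g)$ for small $h\in H$ and small $g$.

Let $\Sigma$ be a small neighbourhood of zero in the orthogonal complement of $\mathfrak h$, in the coordinates $(v,t)$. By the inverse function theorem, both $\hat\Phi$ and the projection to $H\backslash G$ embed $\Sigma$. The size of $\Sigma$ is uniform over all such limits, and its projection contains the image of a fixed box $\mathbb B_\eta$. Define $\iota_\nu$ to be $\Phi_{x_\nu,r_\nu}|_\Sigma$ composed with the inverse of the projection. This gives the first and third properties on that image.

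Replacing $r_\nu$ by $Rr_\nu$ and dilating back gives the same on the image of $\mathbb B_{R\eta}$, for any $R$. Finally, $\operatorname{div}Y_i^{r_\nu}\to0$ and the $L_{e_i}$ preserve the invariant measure. So the logarithm of the density of $\iota_\nu^*dx$ has differential tending to zero, which proves the second property. ∎

**Proposition 8.** *If (b) holds on an open set $U$, then (R) and (L) hold at every point of $U$.*

*Proof.* Suppose (L) fails at a point of $U$. Let $f\ne0$ be a solution for $\pi=\pi_\xi$, where $\xi\in\mathfrak h^\perp$ and $\mathfrak h\in\mathcal H_\partial$. Choose a word $\alpha$ with $\ell=|\alpha|>s$ and $(L^\alpha)^\pi f\ne0$. A power of $\partial_t$ will do.

Fix a unit vector $f_0$. By (H3), $f$ is a Schwartz limit of functions $\pi(\phi(\cdot,t))f_0$, with vector-valued $\phi\in C_c^\infty(G_+)$. By (H1) and (H3), the diagonal coefficient of $f_0$ is a limit of coefficients of unit vectors $h\in C_c^\infty(H\backslash G_0)$ in the regular representation $\varrho$. Put $F(\cdot,t)=\varrho(\phi(\cdot,t))h$.

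The squared $L^2$ norm of any left-invariant derivative of $F(\cdot,t)$ is the integral of that coefficient against a compactly supported function. So for every $\varepsilon>0$ we obtain $F\in C_c^\infty(H\backslash G_+)$ such that, for $\operatorname{len}\beta\le\ell+2$,
$$\|L^\alpha F\|_2\ge c,\qquad\|L^\beta F\|_2\le C,\qquad\|L^\beta P^0F\|_2+\sum_i\|L^\beta B_i^0F|_{t=0}\|_2\le\varepsilon .$$
The constants $c,C$ do not depend on $\varepsilon$.

Let $u_\nu$ be $F\circ\iota_\nu^{-1}$, normalized so that $r^{|\beta|}\|Y^\beta u_\nu\|_2\to\|L^\beta F\|_2$, where $r=r_\nu$. The norms involving $r^mP$ and $r^{m_i}B_i$ converge in the same way, with an extra factor $r^{\lambda/2}$ on the boundary.

For $0\le\sigma<\ell+2$ we have
$$r^\sigma\|g\|_{H^\sigma}\lesssim\sum_{\operatorname{len}\beta\le\ell+2}r^{|\beta|}\|Y^\beta g\|_2 ,$$
on $M$ and on $\partial M$. To see this, use $H^0=L^2$ for $2^k\le1/r$ and (F1) for $2^k>1/r$. So $r^s$ times the right side of (2) for $u_\nu$ is $O(\varepsilon)+o(1)$.

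On the other hand, $r^\ell\|u_\nu\|_{H^\ell}\gtrsim1$ by (F3), and $r^{\ell+1}\|u_\nu\|_{H^{\ell+1}}\lesssim1$. The $H^\sigma$ norm is log-convex in $\sigma$, so $r^s\|u_\nu\|_{H^s}\gtrsim1$. For small $\varepsilon$, this contradicts (2).

If (R) fails, repeat the argument on $H\backslash G$, without the variable $t$. A suitable word $\alpha$ exists: some $d\pi(e_i)f$ is nonzero, and by skew-symmetry so is every $d\pi(e_i)^kf$. The supports avoid $\partial M$ because $t(x_\nu)/r_\nu^\lambda\to\infty$. ∎

**Proof of Theorem A.** Proposition 6 gives (a)⇒(b), Proposition 8 gives (b)⇒(a), and (c)⇒(b) is immediate.

Assume (b). By Proposition 8, Proposition 6 applies at every point of $U$. For a cutoff $\chi$, the commutators $[P,\chi]$ and $[B_i,\chi]$ have weights at most $m-1$ and $m_i-1$. By (F3) and Proposition 6, local regularity improves from $s_0$ to $\min(s,s_0+1)$. Iterating gives the regularity statement in (c).

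A partition of unity then gives (2) with an extra term $\|u\|_{\mathscr A^{s'}}$, for an admissible $s'<s$. This term is absorbed, because (F2) gives $\|u\|_{\mathscr A^{s'}}\le\varepsilon\|u\|_{\mathscr A^s}+C_\varepsilon\|u\|_p$. ∎

## 7. Applications

**Proof of Corollary B.** If (R) and (L) hold everywhere, a partition of unity gives (2) globally. For $s>0$, the inclusion $\mathscr A^s\subset L^p$ is compact, since it is the norm limit of the smoothing operators $\sum_{k\le J}D_k$. This gives a finite-dimensional kernel and closed range, and (c) gives smoothness of the kernel. The converse follows from the open mapping theorem and (b)⇒(a). ∎

**Proof of Corollary C.** In the free frame of §1.2, $P^0=\sum_{j\ge1}L_{v_j}^2+L_{v_0}$, and the $v_j$ generate $\mathfrak g$. If $d\pi(P^0)f=0$, pairing with $f$ and taking real parts gives $d\pi(v_j)f=0$ for $j\ge1$. Then also $d\pi(v_0)f=0$, so $f$ is invariant. This proves (R).

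For (L), let $c_j$ be the $e_0$-component of $v_j$, so that $L^\pi_{v_j}-c_j\partial_t$ is skew-symmetric for each $t$. If $P^\pi f=0$ and $h=\|f\|^2$, then
$$\Big(\sum_{j\ge1}c_j^2\Big)h''+c_0h'=2\sum_{j\ge1}\|L^\pi_{v_j}f\|^2\ge0,\qquad h(\infty)=0 .$$

If $\lambda=1$, then $c_0=0$ and $h$ is convex. Both the Dirichlet and the oblique conditions give $h'(0)=0$, so $h=0$.

If $\lambda=2$, then $c_j=0$ for $j\geq1$, so $c_0h'\ge0$. When $c_0>0$, this forces $h=0$ with no boundary condition. When $c_0<0$, it forces $h=0$ once $h(0)=0$. ∎

**Proof of Corollary D.** Maximal subellipticity gives the $H^\kappa$ estimate for $\mathcal Q$ on the ambient manifold [S2, §6.2.1]. By Proposition 8, $\mathcal Q^0$ is injective in the nontrivial representations of the ambient cone. That cone contains $\Gamma$ and every extension to $\mathfrak g$ of an element of $\Gamma_\partial$. In particular, (R) holds for $(\mathcal Q^0)^*\mathcal Q^0$.

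Let $f$ solve the boundary model problem. Integration by parts gives $\mathcal Q^\pi f=0$. The leading coefficient in $t$ is injective and the Cauchy data vanish, so $f$ is flat at $0$. Extended by zero, $f$ is a smooth vector of $\operatorname{Ind}_{G_0}^G\pi$ annihilated by $\mathcal Q^0$. By (H1), $f=0$. This proves (L).

By Corollary B, the range is closed and the kernel is smooth. Integration by parts shows that the kernel is zero. For smooth data, subtract a smooth extension of the boundary values and apply the Lax–Milgram theorem. The solution lies in $H^\kappa$ and has the required traces [S2, §6.2.1]. Since $\kappa$ is admissible for $p=2$, the solution is smooth by (c).

Smooth data are dense when $q<\infty$, which proves surjectivity in that case. For $q=\infty$, solve with $q=2$ and a slightly smaller $s$, and then apply (c). ∎

**Example 1 (Heisenberg half-space).** Let $Y_0=\partial_t$, $Y_1=\partial_y+t\partial_z$ and $Y_2=\partial_z$, with weights $1,1,2$. Let
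$$P_a=-Y_0^2-Y_1^2+iaY_2,\qquad a\in\mathbb C .$$
Condition (R) excludes the odd integers. The group $G_0$ is abelian, and (L) says that $\pm a$ is not an eigenvalue of $-\partial_t^2+(t-\eta)^2$ on the half-line for any $\eta\in\mathbb R$.

These eigenvalues fill $(1,\infty)$ for the Dirichlet condition. They fill $[\Theta_0,\infty)$ for the Neumann condition, where $\Theta_0\approx0.59$ is the de Gennes constant [FH, §3.2]. So the maximal estimates fail for the Dirichlet problem exactly when $a$ is real with $|a|\ge1$. They fail for the Neumann problem exactly when $a$ is real with $|a|\ge\Theta_0$.

**Example 2 (Grushin half-plane).** Take the same operator on $\{(z,t):t\ge0\}$, now with $Y_1=t\partial_z$. At a boundary point, $\mathcal H=\{\mathbb Re_2\}$ and $\mathcal H_\partial=\{\mathbb Re_1\}$. So $\Gamma$ gives only characters, and (R) holds for every $a$.

For the Dirichlet problem, (L) excludes exactly $\pm a\in\{3,7,11,\dots\}$. Hence the Dirichlet problem for $P_1$ satisfies all the maximal estimates. Yet $P_1$ is not hypoelliptic across $t=0$, since it annihilates $(t^2/2-iz)^{1/2}$.

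## References

[ADN] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, II, *Comm. Pure Appl. Math.* 12 (1959), 17 (1964).

[AMY] I. Androulidakis, O. Mohsen, R. Yuncken, A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer–Nourrigat conjecture, arXiv:2201.12060.

[BCC] A. Baldi, G. Citti, G. Cupini, Schauder estimates at the boundary for sub-Laplacians in Carnot groups, arXiv:1610.03270.

[BGM] A. Banerjee, N. Garofalo, I. Munive, Higher order boundary Schauder estimates in Carnot groups, arXiv:2210.12950.

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge, 2008.

[BL] I. Beltiţă, J. Ludwig, Spectral synthesis for coadjoint orbits of nilpotent Lie groups, arXiv:1412.6323.

[Br] I. Brown, Dual topology of a nilpotent Lie group, *Ann. Sci. École Norm. Sup.* 6 (1973).

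[CG] L. Corwin, F. Greenleaf, *Representations of Nilpotent Lie Groups and Their Applications*, Cambridge, 1990.

[CGG] L. Corwin, F. Greenleaf, G. Grélaud, Direct integral decompositions and multiplicities for induced representations of nilpotent Lie groups, *Trans. Amer. Math. Soc.* 304 (1987).

[Di] J. Dixmier, Opérateurs de rang fini dans les représentations unitaires, *Publ. Math. IHÉS* 6 (1960).

[FH] S. Fournais, B. Helffer, *Spectral Methods in Surface Superconductivity*, Birkhäuser, 2010.

[HN] B. Helffer, J. Nourrigat, *Hypoellipticité maximale pour des opérateurs polynômes de champs de vecteurs*, Birkhäuser, 1985.

[HS] W. Hebisch, A. Sikora, A smooth subadditive homogeneous norm on a homogeneous group, *Studia Math.* 96 (1990).

[Hu] A. Hulanicki, A functional calculus for Rockland operators on nilpotent Lie groups, *Studia Math.* 78 (1984).

[J] D. Jerison, The Dirichlet problem for the Kohn Laplacian on the Heisenberg group I, *J. Funct. Anal.* 43 (1981).

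[KN] J. Kohn, L. Nirenberg, Non-coercive boundary value problems, *Comm. Pure Appl. Math.* 18 (1965).

[Mo1] O. Mohsen, Tangent groupoid and tangent cones in sub-Riemannian geometry, arXiv preprint, 2022.

[Mo2] O. Mohsen, Abstract maximal hypoellipticity and applications, arXiv:2601.13741; Microlocal maximal hypoellipticity from the geometric viewpoint: I, arXiv:2601.22122.

[NSW] A. Nagel, E. Stein, S. Wainger, Balls and metrics defined by vector fields I, *Acta Math.* 155 (1985).

[Po] N. Poulsen, On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups, *J. Funct. Anal.* 9 (1972).

[RS] L. Rothschild, E. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976).

[Si] L. Simon, Schauder estimates by scaling, *Calc. Var. PDE* 5 (1997).

[S1] B. Street, *Maximal Subellipticity*, De Gruyter, 2023.

[S2] B. Street, Function spaces and trace theorems for maximally subelliptic boundary value problems, arXiv preprint, October 2025.

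[S3] B. Street, A priori estimates for maximally subelliptic quadratic forms, arXiv:2602.02441.

[S4] B. Street, Higher-order Gaussian bounds for maximally subelliptic boundary value problems, arXiv:2609.00245.
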